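\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\osc}{osc}
\newcommand{\an}{\mathrm{an}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\Bp}{\mathbf{B}_{+}}
\newcommand{\Bm}{\mathbf{B}_{-}}
\newcommand{\DD}{\mathbb{D}}

\title{Base loci on singular varieties --- A \L ojasiewicz inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative form of the Boucksom--Broustet--Pacienza conjecture for all normal projective varieties, in any characteristic. If a divisor has asymptotic vanishing order $\nu$ at a point, then adding $C\nu^{\theta}$ times an ample divisor removes the point from the base locus, with $C,\theta>0$ independent of the point. We deduce this from a logarithmic modulus of continuity for non-Archimedean plurisubharmonic envelopes, which rests on a three-ball inequality valid uniformly at all points and all small scales.
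\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $X$ be a normal projective variety of dimension $n\geq 1$ over an algebraically closed field $k$, and let $A$ be an ample divisor. The failure of a pseudoeffective class $D\in N^1(X)_{\mathbb R}$ to be nef along a subvariety $V\subsetneq X$ can be measured in two ways.

The first is by vanishing orders. Let $v$ be a real valuation of $k(X)/k$ with center $V$. We call $v$ \emph{normalized} if $v(\mathfrak m_V)=1$, where $\mathfrak m_V$ is the maximal ideal of $\mathcal O_{X,V}$. The numerical vanishing order, or Lelong number, of $D$ is
\[
\nu(D,v)=\lim_{\epsilon\to0+}\inf\bigl\{v(E): E\geq 0\text{ is $\mathbb Q$-Cartier},\ D+\epsilon A-E\text{ is ample}\bigr\}.
\]
The second is by the amount of positivity $tA$ that must be added before $V$ leaves the augmented base locus $\Bp(D+tA)$.

When $X$ is smooth, the first quantity controls the second:
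\begin{equation}\label{eq:linear}
V\not\subseteq \Bp(D+tA)\quad\text{for all } t>C\nu(D,v).
\end{equation}
One proves this by differentiating sections, as in Nakamaye's work \cite{Nak00}, or by the uniform global generation of multiplier ideals and test ideals \cite{ELMNP06,Mus13}. Estimates of this type are an ingredient in the description of $\Bp$ by restricted volumes \cite{ELMNP09}.

Neither method works at a general singular point. The vector fields may all vanish there, and the multiplier ideal is already non-trivial for $D=0$. Even the qualitative content of \eqref{eq:linear}, namely that $\nu(D,v)=0$ forces $V\not\subseteq\Bm(D)$, was left as a conjecture by Boucksom--Broustet--Pacienza \cite[Conjecture~2.7]{BBP13}. It was proved for klt singularities by Cacciola--Di Biagio \cite{CDB13} and for strongly $F$-regular singularities by Sato \cite{Sat18}. See Iwane \cite{Iwa26} for mixed characteristic.

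The conjecture is closely tied to the envelope conjecture of Boucksom--Jonsson \cite[Conjecture~5.14]{BJ22}, which has recently been solved by Wu \cite{Wu26} and Fang--Han--Xia \cite{FHX26}. The envelope property is again a qualitative statement. To our knowledge, no substitute for \eqref{eq:linear}, with any rate at all, has been available on arbitrary normal varieties. The purpose of this paper is to provide one.

\subsection{Main results}
Our first theorem is an inequality of \L ojasiewicz type between the two measurements.

\begin{maintheorem}\label{thm:A}
There is $\theta>0$, depending only on $X$, with the following property. For every bounded set $\mathcal K\subseteq N^1(X)_{\mathbb R}$ there is $C=C(X,A,\mathcal K)$ such that
\[
V\not\subseteq\Bp(D+tA)\quad\text{for all }t>C\nu(D,v)^{\theta},
\]
whenever $D\in\mathcal K$ is pseudoeffective and $v$ is a normalized valuation with center $V$.
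\end{maintheorem}

Nothing is assumed about the singularities of $X$ or the characteristic of $k$, and the constants do not depend on $V$ or $v$. The case $\nu(D,v)=0$ is the conjecture of \cite{BBP13}. What we claim as new is the estimate.

Applying Theorem~\ref{thm:A} to $D-tA$ gives a singular version of Nakamaye's lower bound for vanishing orders.

\begin{corollary}
Let $D$ be big. There is $c>0$ such that
\[
\nu(D-tA,v)\geq c\,t^{1/\theta}
\]
for every $t>0$ with $D-tA$ pseudoeffective and every normalized valuation $v$ whose center lies in $\Bp(D)$.
\end{corollary}

Combining Theorem~\ref{thm:A} with the loss of mass inequality of Xia \cite{Xia26}, we find that a small loss of volume can only cause a small change of the base locus.

\begin{maintheorem}\label{thm:B}
For every bounded set $\mathcal K\subseteq N^1(X)_{\mathbb R}$ there is $C$ with the following property. Let $D$ and $E\geq0$ be $\mathbb Q$-Cartier $\mathbb Q$-divisors with $D\in\mathcal K$ and $D-E$ big. If
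\[
t>C\left(1-\frac{\vol(D-E)}{\vol D}\right)^{\theta/n},
\]
then every closed point of $\Bp(D-E+tA)$ lies in $\Bm(D)$.
\end{maintheorem}

Both theorems come from a regularity result in non-Archimedean pluripotential theory. Let $K$ be an algebraically closed field, complete for a non-trivial non-Archimedean absolute value. Mixed characteristic is allowed. We call a variety over $K$ \emph{unibranch} if its normalization map is bijective.

Let $X\subseteq\mathbb P^N_K$ be a projective variety and $f$ a bounded function on its Berkovich space $X^{\an}$. We write $P(f)$ for the plurisubharmonic envelope of $f$ with respect to $\mathcal O(1)$, and $\osc_Tf$ for the largest oscillation of $f$ on a ball of chordal radius $e^{-T}$. The precise definitions are in Section~\ref{subsec:env}.

\begin{maintheorem}\label{thm:C}
Let $X\subseteq\mathbb P^N_K$ be a unibranch projective variety. There are $\gamma,C>0$ such that for every bounded function $f\colon X^{\an}\to\mathbb R$, with $\omega=1+\sup f-\inf f$, we have
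\[
\osc_TP(f)\leq\osc_Sf+C\omega\left(\frac ST\right)^{\gamma}\quad\text{for all }T\geq S\geq\omega.
\]
\end{maintheorem}

A model function is constant on balls of a fixed small radius. Its envelope therefore satisfies
\[
|P(f)(x)-P(f)(y)|\leq C_f\,|\log d(x,y)|^{-\gamma}
\]
everywhere, including across the singular locus.

The unibranch hypothesis enters only through the following three-ball inequality. Here $B(x,T)$ denotes the ball in $X$ with center $x$ and radius $e^{-T}$.

\begin{maintheorem}\label{thm:D}
Let $X\subseteq\mathbb P^N_K$ be a unibranch projective variety and let $\Lambda\geq1$. There are $C,T_0\geq1$ such that
\[
\sup_{B(x,T)}\log|s|\leq\Bigl(1-\frac1C\Bigr)\sup_{B(x,T/C)}\log|s|+\frac1C\sup_{B(x,\Lambda T)}\log|s|
\]
for every extension $K'$ of $K$ as in Section~\ref{subsec:env}, every $x\in X(K')$, every $T\geq T_0$, and every homogeneous polynomial $s$ over $K'$ not vanishing identically on $X$.
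\end{maintheorem}

The constants are independent of the center, the scale and the degree of $s$. In particular, $x$ may approach the singular locus at a speed comparable to the radius. One may view Theorem~\ref{thm:D} as a form of Izumi's inequality \cite{Izu85} with a moving center.

To prove Theorem~\ref{thm:C}, we project $X$ finitely onto $\mathbb P^n$ and argue by induction on the number of sheets that are close to a given point. Where this number is stable over a range of scales, plurisubharmonic functions can be translated. Where it drops, Theorem~\ref{thm:D} and the inductive hypothesis gain a fixed fraction of the oscillation. A barrier deals with the places where it increases.

Several ingredients have classical models. The use of translations goes back to Walsh \cite{Wal68}, and the iteration is the hole-filling device of Widman \cite{Wid71}. Our gluing lemma is a version of Rossi's local maximum principle \cite{Ros60}, which Forn\ae ss--Narasimhan \cite{FN80} applied to plurisubharmonic functions on singular complex spaces. We use neither resolution of singularities nor the results of \cite{Wu26,FHX26}.

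Our exponents are not explicit, and we do not know whether one can take $\theta=1$. In particular, we do not obtain the continuity of restricted volumes from \cite[Theorem~5.7]{ELMNP09} on singular varieties. See \cite{BCL14} for a discussion of that stronger statement.

\section{Preliminaries}
Until the end of Section~\ref{sec:modulus}, $K$ is as above and $X\subseteq\mathbb P^N_K$ is an integral projective variety of dimension $n\geq1$. We write $K^{\circ}$ for the valuation ring and set $\Gamma=\log|K^{\times}|$, a dense $\mathbb Q$-subspace of $\mathbb R$.

\subsection{Envelopes}\label{subsec:env}
By an \emph{extension} of $K$ we mean a complete algebraically closed valued field $K'\supseteq K$ with $|K'^{\times}|=\mathbb R_{>0}$. A \emph{point} of $X$ is an element of $X(K')$ for some extension $K'$. Each point induces an element of $X^{\an}$, and all elements arise in this way. We may therefore evaluate functions on $X^{\an}$ at points.

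Let $\widehat X\subseteq\mathbb A^{N+1}$ be the cone over $X$, and let $\|\cdot\|$ be the maximum norm. We use the same letter for a point of $X$ and for a representative in $\widehat X\setminus\{0\}$. The chordal distance
\[
d(x,y)=\frac{\max_{i,j}|x_iy_j-x_jy_i|}{\|x\|\,\|y\|}
\]
is an ultrametric. For $x\in X(K')$ and $T>0$, put
\[
B(x,T)=\{y\in X(K'):d(x,y)\leq e^{-T}\}.
\]
This is the image of $\{y\in\widehat X(K'):\|y-x\|\leq e^{-T}\|x\|\}$. For a bounded function $f$ on $X^{\an}$, let $\osc_Tf$ be the supremum of $|f(x)-f(y)|$ over all points $x$ and all $y\in B(x,T)$.

If $s$ is a homogeneous polynomial of degree $m$, or a homogeneous rational function of degree $m$ defined at $x$, we put $|s|(x)=|s(x)|/\|x\|^m$.

\begin{definition}
A \emph{Fubini--Study function} is a real-valued function on $X^{\an}$ of the form
\begin{equation}\label{eq:FS}
\max_i\frac1{m_i}\log|s_i|,
\end{equation}
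where the $s_i$ are finitely many homogeneous polynomials over $K$ of degrees $m_i\geq1$. We denote the set of these functions by $\FS$.

A real-valued function on an open subset of $X^{\an}$ is \emph{locally Fubini--Study} if it has the form \eqref{eq:FS} near each point, where the $s_i$ are now homogeneous rational functions whose denominators do not vanish at that point.
\end{definition}

Both classes consist of continuous functions and contain the constants in $\Gamma$. They are stable under finite maxima, under rational convex combinations, and under adding constants in $\Gamma$.

The \emph{envelope} of a bounded function $f$ is
\[
P(f)=\sup\{\varphi\in\FS:\varphi\leq f\}.
\]
The operator $P$ is increasing, and $P(f+c)=P(f)+c$ for all $c\in\mathbb R$.

\begin{proposition}\label{prop:local}
A locally Fubini--Study function on $X^{\an}$ is a uniform limit of Fubini--Study functions.
\end{proposition}
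\begin{proof}
This combines two known results. The function defines a piecewise $\mathbb Q$-linear metric on $\mathcal O(1)$ which is semipositive at every point. By Gubler--Martin \cite[Sections~2 and~3]{GM19}, such a metric comes from a $\mathbb Q$-line bundle on a model of $X$ that is nef on the special fiber. A nef model metric on an ample line bundle is a uniform limit of Fubini--Study metrics, see \cite[Section~7]{BE21}.
\end{proof}

\begin{lemma}\label{lma:max}
Let $\Omega\subseteq X^{\an}$ be open, let $u$ be locally Fubini--Study on a neighborhood of $\overline\Omega$, and let $c\in\mathbb R$. Assume that $u-c\leq f$ on $\Omega$ and $u-c\leq P(f)$ on $\partial\Omega$. Then $u-c\leq P(f)$ on $\Omega$.
\end{lemma}
\begin{proof}
Take $c'\in\Gamma$ with $c'>c$. Since $\partial\Omega$ is compact, there is $\varphi\in\FS$ with $\varphi\leq f$ such that $u-c'<\varphi$ near $\partial\Omega$. Let $\psi$ be $\max\{u-c',\varphi\}$ on $\Omega$ and $\varphi$ elsewhere. Then $\psi$ is locally Fubini--Study and $\psi\leq f$. Proposition~\ref{prop:local} gives $\psi\leq P(f)$. Now let $c'\to c$.
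\end{proof}

\subsection{The sheets of a finite projection}\label{subsec:proj}
A linear change of coordinates multiplies $d$ by a bounded factor. It changes $\log\|\cdot\|$ by a bounded function that is constant on balls of some fixed radius. Hence it affects only the constants in Theorems~\ref{thm:C} and~\ref{thm:D}.

We may thus assume that
\[
\pi\colon\widehat X\to\mathbb A^{n+1},\qquad \pi(x)=(x_0,\dots,x_n)
\]
is finite and separable. Let $\Delta$ be its degree. After rescaling the remaining coordinates, we may also assume that $\|x\|=\|\pi(x)\|$ on $\widehat X$.

Let $R$ be the coordinate ring of $\widehat X$. An element $g\in R\otimes_KK'$ has a characteristic polynomial $\chi_g(w,Y)\in K'[w][Y]$ with respect to $\pi$. For each $w\in K'^{\,n+1}$, the points of $\pi^{-1}(w)$ can be listed with repetitions as $y_1,\dots,y_\Delta$ so that
\begin{equation}\label{eq:char}
\chi_g(w,Y)=\prod_{j=1}^{\Delta}\bigl(Y-g(y_j)\bigr)\quad\text{for all }g.
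\end{equation}
To see this, choose a point above $w$ on the Galois closure of $\pi$ and take its $\Delta$ images in $\widehat X$. Every $y\in\pi^{-1}(w)$ occurs, because $\chi_g(w,g(y))=0$ for all $g$. We call the $y_j$ the \emph{sheets} over $w$.

We call a linear form $\ell$ \emph{integral} if its coefficients lie in $K^{\circ}$. Then $\chi_\ell$ is homogeneous of degree $\Delta$ and has coefficients in $K^{\circ}$. The residue field of $K$ is infinite, so for any finite set of vectors there is an integral $\ell$ with $|\ell(z)|=\|z\|$ for all $z$ in the set.

\begin{lemma}\label{lma:move}
Let $r<1$ and $\|w'-w\|\leq r\|w\|$. Then every sheet over $w'$ lies within distance $r^{1/\Delta}\|w\|$ of a sheet over $w$.
\end{lemma}
\begin{proof}
We may assume that $\|w\|=1$. Let $y'$ be a sheet over $w'$. Choose an integral $\ell$ with $|\ell(y'-y_j)|=\|y'-y_j\|$ for all $j$. Then
\[
\prod_j\|y'-y_j\|=\bigl|\chi_\ell(w,\ell(y'))-\chi_\ell(w',\ell(y'))\bigr|\leq r.\qedhere
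\]
\end{proof}

\begin{lemma}\label{lma:split}
Let $Z$ be a connected reduced $K'$-affinoid space with a morphism to $\mathbb A^{n+1}$. Let $Z'$ be an open and closed subset of the pull-back of $\widehat X$ to $Z$, and let $g\in R\otimes_KK'$. Then the polynomial $\prod_{y_j\in Z'}(Y-g(y_j))$ has constant degree on $Z$, and its coefficients are analytic.
\end{lemma}
\begin{proof}
Write the idempotent of $Z'$ as $\sum_kh_kg_k$, with $h_k\in\mathcal O(Z)$ and $g_k\in R$. The characteristic polynomial of $g\sum_kt_kg_k$ depends polynomially on $(w,t)$. Substituting $t_k=h_k$, we see that $\prod_{y_j\in Z'}(1-Yg(y_j))$ has analytic coefficients. For $g=1$ this product is a power of $1-Y$. The exponent is constant because $Z$ is connected.
\end{proof}

\section{The three-ball inequality}
We shall use Hadamard's three-circle theorem in the following form. Write $\DD(w,\rho)$ for the closed polydisc with center $w$ and radius $\rho$. If $b$ is analytic and bounded by $1$ on $\DD(w,r)$, then for $0<\rho\leq\rho'<r$,
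\begin{equation}\label{eq:circles}
\log\sup_{\DD(w,\rho')}|b|\leq\frac{\log(r/\rho')}{\log(r/\rho)}\,\log\sup_{\DD(w,\rho)}|b|.
\end{equation}

If Theorem~\ref{thm:D} failed, the sheets near $x$ could be sorted into those on which $s$ is large and those on which it is small. We shall show that in the limit this splits an analytic branch of $X$ into two.

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Suppose that the theorem fails for some $\Lambda$. For each integer $i\geq1$, choose a counterexample $(K_i,x_i,T_i,s_i)$ for the constants $C=T_0=i$.

Replace the absolute value of $K_i$ by its $(1/T_i)$-th power. All norms and balls over $K_i$ refer to the new absolute value from now on. Lemmas~\ref{lma:move} and~\ref{lma:split} remain valid. After scaling $x_i$ and $s_i$, we have $\|x_i\|=1$ and
\begin{equation}\label{eq:fail}
\sup_{B(x_i,1/i)}|s_i|=1,\qquad\sup_{B(x_i,\Lambda)}|s_i|=e^{-N_i},\qquad\sup_{B(x_i,1)}|s_i|>e^{-N_i/i}
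\end{equation}
for some real number $N_i>0$. Put $w_i=\pi(x_i)$.

\textbf{Step 1}. We construct the limit.

Fix a non-principal ultrafilter on the set of indices. Limits are taken along it, and assertions involving $i$ are meant for all $i$ in a member of the ultrafilter. Let $\mathcal R$ be the ring of sequences $(c_i)$ with $c_i\in K_i$ and $\lim|c_i|\leq1$. Let $k'$ be its quotient by the ideal of sequences with $\lim|c_i|<1$. Then $k'$ is a field. Since $T_i\to\infty$, the constant sequences embed $K$ into $k'$.

The $x_i$ define a point $\tilde x\in\widehat X(k')\setminus\{0\}$. Put $\tilde w=\pi(\tilde x)$. The sheets $y_{i,1},\dots,y_{i,\Delta}$ over $w_i$ define points $\tilde y_1,\dots,\tilde y_\Delta$, and \eqref{eq:char} holds over $\tilde w$ for all $g\in R$. In particular, these points exhaust the fiber over $\tilde w$. Let $\mu\geq1$ be the number of $j$ with $\tilde y_j=\tilde x$.

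Choose a general integral linear form $\ell$. Then $\chi_\ell$ has non-zero discriminant, and $\ell(\tilde y_j)\neq\ell(\tilde x)$ whenever $\tilde y_j\neq\tilde x$.

Let $\mathcal A=k'[[w-\tilde w]]$. The ring $R\otimes_{K[w]}\mathcal A$ is the product of the complete local rings of $\widehat X_{k'}$ at the distinct points $\tilde y$ of the fiber. Accordingly,
\[
\chi_\ell=\prod_{\tilde y}\chi^{\tilde y}\quad\text{in }\mathcal A[Y],
\]
where $\chi^{\tilde y}$ is monic and specializes at $\tilde w$ to a power of $Y-\ell(\tilde y)$. The factor $\chi^{\tilde x}$ has degree $\mu$.

The normalization of $X$ is geometrically normal, and it maps to $X$ by a universal homeomorphism. By Zariski's theorem on analytic normality, the complete local ring of $\widehat X_{k'}$ at $\tilde x$ is therefore a domain. Thus $\chi^{\tilde x}$ is a power of an irreducible polynomial over the fraction field of $\mathcal A$. It has no multiple roots, so it is irreducible.

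It therefore suffices to produce a monic factor $\widetilde F$ of $\chi_\ell$ in $\mathcal A[Y]$ with
\begin{equation}\label{eq:goal}
\widetilde F(\tilde w,Y)=\bigl(Y-\ell(\tilde x)\bigr)^q,\qquad 1\leq q<\mu.
\end{equation}
Indeed, such a factor is coprime to $\chi^{\tilde y}$ for $\tilde y\neq\tilde x$. It then divides $\chi^{\tilde x}$, which is a contradiction.

\textbf{Step 2}. We determine $q$.

Choose $r_i<1$ with $\lim r_i=1$ such that
\[
r_i^{1/\Delta}\leq e^{-1/i},\qquad r_i^{1/\Delta}<\|y_{i,j}-x_i\|\quad\text{whenever }\tilde y_j\neq\tilde x.
\]
Call a sheet over a point of $\DD(w_i,r_i)$ \emph{near} if it lies within $r_i^{1/\Delta}$ of $x_i$. By Lemma~\ref{lma:move}, the distance from $x_i$ to any other sheet is one of the numbers $\|y_{i,j}-x_i\|$ with $\tilde y_j\neq\tilde x$. So the near sheets form an open and closed set. By Lemma~\ref{lma:split}, there are exactly $\mu$ of them over each point.

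For $1\leq k\leq\mu$, let $b_{i,k}$ be the $k$-th elementary symmetric function of the values of $s_i$ on the near sheets. It is analytic on $\DD(w_i,r_i)$ and bounded by $1$. Call $k$ \emph{negligible} if
\[
\lim\frac1{N_i}\log\sup_{\DD(w_i,\rho)}|b_{i,k}|<0,
\]
where the value $-\infty$ is allowed. By \eqref{eq:circles}, this condition does not depend on $\rho\in(0,1)$.

The index $\mu$ is negligible. Indeed, by Lemma~\ref{lma:move}, over each point of $\DD(w_i,e^{-\Delta\Lambda})$ there is a sheet within $e^{-\Lambda}$ of $x_i$. So $|b_{i,\mu}|\leq e^{-N_i}$ on this polydisc.

On the other hand, a point $y\in\widehat X$ with $\|y-x_i\|\leq e^{-1}$ is a near sheet, and hence
\[
|s_i(y)|\leq\max_k|b_{i,k}(\pi(y))|^{1/k}.
\]
By \eqref{eq:fail}, some index is not negligible. Let $q$ be the largest such index. Then $1\leq q<\mu$.

\textbf{Step 3}. We factor $\chi_\ell$ on a large subset of the polydisc.

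Choose $a_i\in\DD(w_i,e^{-1})$ at which $|b_{i,q}|$ attains its maximum on this polydisc. Then
\[
|b_{i,q}(a_i)|=e^{-\epsilon_iN_i},\qquad\lim\epsilon_i=0,
\]
and $|b_{i,q}|$ is constant on the open polydisc $U_i=\{\|w-a_i\|<e^{-1}\}$.

Fix $\rho\in(e^{-1},1)$. There is $\beta>0$ such that $|b_{i,k}|\leq e^{-(\mu+2)\beta N_i}$ on $\DD(a_i,\rho)=\DD(w_i,\rho)$ for all $k>q$. Put
\[
Z_i=\bigl\{w\in\DD(a_i,\rho):|b_{i,q}(w)|\geq e^{-\beta N_i}\bigr\}\supseteq U_i.
\]
Over a point of $Z_i$, let $1\geq\lambda_1\geq\dots\geq\lambda_\mu$ be the absolute values of $s_i$ on the near sheets. Then
\[
\lambda_q\geq\lambda_1\cdots\lambda_q\geq e^{-\beta N_i}.
\]
Let $k>q$ be the last index with $\lambda_k=\lambda_{q+1}$. We have
\[
e^{-(\mu+2)\beta N_i}\geq|b_{i,k}|=\lambda_1\cdots\lambda_k\geq e^{-\beta N_i}\lambda_{q+1}^{\mu},
\]
so $\lambda_{q+1}\leq e^{-(1+1/\mu)\beta N_i}$.

The $q$ near sheets on which $|s_i|$ is largest thus form an open and closed set over $Z_i$. Let $F_i$ be the product of $Y-\ell(y)$ over these sheets, and let $H_i$ be the product over the other $\Delta-q$ sheets. Then $\chi_\ell=F_iH_i$. The coefficients of $F_i$ and $H_i$ are bounded by $1$, and they are analytic by Lemma~\ref{lma:split}. Their germs at $a_i$ do not depend on $\rho$.

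\textbf{Step 4}. We bound the Taylor coefficients at $a_i$.

Let $c$ be a coefficient of $F_i$ or $H_i$, and let $z\in K_i^{n+1}$ with $\|z\|=1$. The set
\[
\{t:|t|\leq\rho,\ a_i+tz\in Z_i\}
\]
is a closed disc with finitely many disjoint open discs removed. Denote their centers and radii by $t_h$ and $\rho_h$. Then $|t_h|\geq e^{-1}$, and $|b_{i,q}(a_i+tz)|\leq e^{-\beta N_i}$ for $|t-t_h|\leq\rho_h$. Applying \eqref{eq:circles} in the variable $t$, with center $t_h$, we find
\[
\epsilon_i\geq\beta\,\frac{\log(r_i/\rho)}{\log(r_i/\rho_h)}.
\]
Hence $\rho_h\leq\delta_i$, where $\delta_i$ is independent of $z$ and $h$, and $\lim\delta_i=0$.

The non-Archimedean Mittag-Leffler decomposition \cite[Section~2.2]{FvdP04} gives
\[
c(a_i+tz)=\sum_{k\geq0}c_kt^k+\sum_h\sum_{k\geq1}\frac{c_{h,k}}{(t-t_h)^k},\qquad|c_k|\leq\rho^{-k},\quad|c_{h,k}|\leq\rho_h^k.
\]
So the Taylor coefficient of $t^m$ at $t=0$ is bounded by $\max\{\rho^{-m},\delta_ie^{m+1}\}$. Since $z$ is arbitrary, the same bound holds for all Taylor coefficients of order $m$ of $c$ at $a_i$.

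Take the limit in $i$, and then let $\rho\to1$. We conclude that each Taylor coefficient of the $F_i$ and of the $H_i$ defines an element of $\mathcal R$. The sequence $(a_i)$ reduces to $\tilde w$, so we obtain a factorization $\chi_\ell=\widetilde F\widetilde H$ in $\mathcal A[Y]$.

By Lemma~\ref{lma:move}, each near sheet over $a_i$ lies within $e^{-1/\Delta}$ of a near sheet over $w_i$. It therefore reduces to $\tilde x$. This proves \eqref{eq:goal}.
\end{proof}

\section{The modulus of continuity}\label{sec:modulus}

\subsection{Two auxiliary functions}
Let $x$ be a point of $X$ and let $y_1,\dots,y_\Delta$ be the sheets over $\pi(x)$. Arrange the numbers $-\log(\|y_j-x\|/\|x\|)$ in decreasing order:
\[
\infty=t_1(x)\geq t_2(x)\geq\dots\geq t_\Delta(x)\geq0.
\]
We also put $t_{\Delta+1}=0$. For $\sigma\in\Gamma_{>0}$, define
\[
\Theta_\sigma=\sum_{j=1}^{\Delta}\min\{\sigma,t_j\}.
\]

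\begin{lemma}\label{lma:barrier}
We have $-\Theta_\sigma/\Delta\in\FS$. The functions $t_j\colon X^{\an}\to[0,\infty]$ are continuous.
\end{lemma}
\begin{proof}
Take $\varepsilon\in K$ with $|\varepsilon|=e^{-\sigma}$, and consider
\[
\prod_j\bigl(\ell(y_j-x)+\varepsilon\ell'(x)\bigr)
\]
as a polynomial in the coefficients of two indeterminate linear forms $\ell,\ell'$. By \eqref{eq:char}, its coefficients are homogeneous polynomials of degree $\Delta$ in $x$. The Gauss norm is multiplicative, so their largest absolute value is
\[
\prod_j\max\bigl\{\|y_j-x\|,e^{-\sigma}\|x\|\bigr\}=e^{-\Theta_\sigma(x)}\|x\|^{\Delta}.
\]
This proves the first assertion.

The decreasing $\Delta$-tuples in $[0,\infty]$ form a compact space. On it, the map $(t_j)_j\mapsto(\sum_j\min\{\sigma,t_j\})_{\sigma\in\Gamma_{>0}}$ is continuous and injective, and hence an embedding. The second assertion follows.
\end{proof}

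The next lemma says that translations are available wherever there is a gap between the sheets.

\begin{lemma}\label{lma:translate}
Let $\sigma\in\Gamma_{>0}$, and let $\varphi=\max\{m^{-1}\log|s|,0\}$ for a homogeneous polynomial $s$ of degree $m\geq1$ over $K$. For $x\in X(K')$, let $M(x)$ be the supremum of $\varphi(y)$ over all $y\in\widehat X(K')$ with
\begin{equation}\label{eq:adm}
\|y-x\|\leq e^{-3\sigma}\|x\|,\qquad\|\pi(y)-\pi(x)\|\leq e^{-4\Delta\sigma}\|x\|.
\end{equation}
Then $M$ defines a locally Fubini--Study function on the open set
\[
W=\{t_j\notin[2\sigma,4\sigma]\text{ for all }j\}\subseteq X^{\an}.
\]
\end{lemma}
\begin{proof}
Fix $\xi\in W$. Choose an integral $\ell$ and an index $i$ such that, at $\xi$, we have $|\ell(y_j-x)|=\|y_j-x\|$ for all $j$ and $|x_i|=\|x\|$. The absolute values of the roots of a monic polynomial vary continuously. Together with Lemma~\ref{lma:barrier}, this gives a neighborhood of $\xi$ on which $|x_i|>e^{-\sigma}\|x\|$ and each sheet $y_j$ satisfies one of
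\begin{equation}\label{eq:alt}
\|y-x\|\leq e^{-4\sigma}\|x\|\qquad\text{or}\qquad|\ell(y-x)|>e^{-2\sigma}\|x\|.
\end{equation}
We work on this neighborhood.

Take $c,\varepsilon\in K$ with $|c|=e^{-3\sigma}$ and $|\varepsilon|=e^{-4\Delta\sigma}$. The vectors within distance $|\varepsilon|\|x\|$ of $\pi(x)$ are exactly those of the form
\[
w'=(1+\varepsilon U)\pi(x),
\]
where $U$ is a square matrix over $K'^{\circ}$. Let $y'_1,\dots,y'_\Delta$ be the sheets over $w'$. By Lemma~\ref{lma:move}, each of them also satisfies one of the alternatives in \eqref{eq:alt}. The first alternative holds exactly for the sheets satisfying \eqref{eq:adm}.

Put $h_j=\ell(y'_j-x)-cx_i$. In the first case $|h_j|=|cx_i|$, and in the second case $|h_j|\geq e^{\sigma}|cx_i|$. In both cases $|h_j|>e^{-4\sigma}\|x\|$.

Let $p(x)=\chi_\ell(\pi(x),\ell(x)+cx_i)$. Up to sign, $\prod_jh_j$ equals $\chi_\ell(w',\ell(x)+cx_i)$. This differs from $p(x)$ by at most $e^{-4\Delta\sigma}\|x\|^{\Delta}$. Hence
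\[
\prod_j|h_j|=|p(x)|\neq0.
\]

Fix an integer $k\geq1$ with $e^{-k\sigma}\sup_{X^{\an}}|s|\leq1$, and put
\[
\zeta_j=s(y'_j)\Bigl(cx_i\prod_{j'\neq j}h_{j'}\Bigr)^k.
\]
The number $|\zeta_j|\,|p(x)|^{-k}\|x\|^{-m}$ equals $|s|(y'_j)$ if $y'_j$ satisfies \eqref{eq:adm}, and it is at most $1$ otherwise.

The product $\prod_{j'\neq j}h_{j'}$ is a polynomial in $h_j$ and in the elementary symmetric functions of $h_1,\dots,h_\Delta$. By \eqref{eq:char}, the $q$-th elementary symmetric function of the $\zeta_j$ is therefore a polynomial
\[
\sum_\alpha E_{q,\alpha}(x)U^{\alpha},
\]
where $E_{q,\alpha}$ is defined over $K$ and homogeneous of degree $q(m+k\Delta)$. Now $\max_j|\zeta_j|$ is the maximum over $q$ of the $q$-th root of the absolute value of this polynomial. Taking the supremum over $U$ gives
\[
M=\max\Bigl\{0,\ \max_{q,\alpha}\frac1{qm}\log\Bigl|\frac{E_{q,\alpha}}{p^{qk}}\Bigr|\Bigr\}.\qedhere
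\]
\end{proof}

\subsection{Decay of the oscillation}

\begin{proposition}\label{prop:decay}
Assume that $X$ is unibranch. There are an integer $\Lambda\geq2$ and $\kappa\in(0,1)$ with the following property. Let $f$ be a bounded function on $X^{\an}$ and let $T\in\Gamma$. If $T\geq1+\sup f-\inf f$ and $\osc_Tf=0$, then
\[
\osc_{\Lambda T}P(f)\leq\kappa\osc_TP(f).
\]
\end{proposition}
\begin{proof}
We may assume that $\inf f=0$. Write $Q=P(f)$ and $G=\osc_TQ$. Then $0\leq Q\leq f\leq T$ and $G\leq T$. We may assume that $G>0$.

By induction on $\mu=0,\dots,\Delta$, we find an integer $\Lambda_\mu\geq1$ and $\kappa_\mu\in[0,1)$, independent of $f$ and $T$, for which the following holds.

\medskip
\noindent$(\mathrm H_\mu)$\quad If $\tau\in\Gamma$, $\tau\geq T$ and $t_{\mu+1}(x)<\tau$, then $\displaystyle\sup_{B(x,\Lambda_\mu\tau)}Q\leq Q(x)+\kappa_\mu G$.
\medskip

Since $t_1=\infty$, the statement $(\mathrm H_0)$ is vacuous, and we take $\Lambda_0=1$ and $\kappa_0=0$. Since $t_{\Delta+1}=0$, the statement $(\mathrm H_\Delta)$ implies the proposition. Assume now that $(\mathrm H_{\mu-1})$ holds.

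\textbf{Step 1}. We choose the constants.

Let $C,T_0$ be given by Theorem~\ref{thm:D} for $\Lambda=2\Lambda_{\mu-1}$, and put
\[
\kappa'=1-\frac{1-\kappa_{\mu-1}}{C}\in[\kappa_{\mu-1},1).
\]
Fix an integer $L\geq\max\{C,T_0\}$ with $4\Delta/L<1-\kappa'$, and put
\[
\kappa_\mu=\kappa'+\frac{4\Delta}{L},\qquad\Lambda_\mu=\max\{4\Delta L,\,6L\Lambda_{\mu-1}\}.
\]

Let $\tau$ and $x_0$ satisfy the hypotheses of $(\mathrm H_\mu)$, and set $\sigma=L\tau$. If $t_\mu(x_0)<6\sigma$, the conclusion follows from $(\mathrm H_{\mu-1})$ applied with $6\sigma$. Otherwise $x_0$ lies in the open set
\[
\Omega=\{t_\mu>5\sigma,\ t_{\mu+1}<\sigma\}.
\]

\textbf{Step 2}. We construct a competitor on $\Omega$.

The function $Q$ is the supremum of the functions $\varphi=\max\{m^{-1}\log|s|,0\}$ with $\varphi\leq f$. Fix one of them, and let $M$ and $W$ be as in Lemma~\ref{lma:translate}. Then $\overline\Omega\subseteq W$, and
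\begin{equation}\label{eq:sandwich}
\sup_{B(x,4\Delta\sigma)}\varphi\leq M(x)\leq\sup_{B(x,3\sigma)}\varphi.
\end{equation}
Since $3\sigma\geq T$, we get $0\leq M\leq f$ and $M\leq Q+G$.

Choose a rational number $\lambda$ with $G\leq\lambda\sigma\leq2G$. Then $\Delta\lambda\leq2\Delta/L<1$. By Lemmas~\ref{lma:barrier} and~\ref{lma:translate}, the function
\[
u=(1-\Delta\lambda)M-\lambda(\Theta_\sigma-\mu\sigma)
\]
is locally Fubini--Study on $W$. On $\overline\Omega$ we have $\Theta_\sigma\geq\mu\sigma$, and so $u\leq M\leq f$.

\textbf{Step 3}. We show that $u\leq Q+\kappa'G$ on $\partial\Omega$.

Let $x$ be a point of $\partial\Omega$. Then $t_{\mu+1}(x)=\sigma$ or $t_\mu(x)=5\sigma$.

In the first case, $\Theta_\sigma(x)\geq(\mu+1)\sigma$. Thus
\[
u(x)\leq M(x)-\lambda\sigma\leq M(x)-G\leq Q(x).
\]

In the second case, $(\mathrm H_{\mu-1})$ applies at $x$ with $6\sigma$. Moreover $3\sigma\geq T_0$ and $3\sigma/C\geq T$. The inequality in Theorem~\ref{thm:D} holds for constant functions and passes to maxima, so it holds for $\varphi$. We obtain
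\begin{align*}
u(x)\leq\sup_{B(x,3\sigma)}\varphi
&\leq\Bigl(1-\frac1C\Bigr)\sup_{B(x,3\sigma/C)}Q+\frac1C\sup_{B(x,6\Lambda_{\mu-1}\sigma)}Q\\
&\leq Q(x)+\Bigl(1-\frac1C+\frac{\kappa_{\mu-1}}C\Bigr)G=Q(x)+\kappa'G.
\end{align*}

\textbf{Step 4}. We conclude.

Lemma~\ref{lma:max} gives $u(x_0)\leq Q(x_0)+\kappa'G$. Since $t_{\mu+1}(x_0)<\tau$, we have $\Theta_\sigma(x_0)\leq\mu\sigma+\Delta\tau$. We also have $M(x_0)\leq T\leq\tau$. Therefore
\[
M(x_0)\leq u(x_0)+2\Delta\lambda\tau\leq Q(x_0)+\Bigl(\kappa'+\frac{4\Delta}L\Bigr)G.
\]
Using \eqref{eq:sandwich} and taking the supremum over $\varphi$, we obtain $(\mathrm H_\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
For $\xi\in X^{\an}$, let $f_S(\xi)$ be the infimum of $f(y)$, where $x$ runs over the points inducing $\xi$ and $y\in B(x,S)$. Any two points inducing $\xi$ become equal in a common extension, and $d$ is an ultrametric. It follows that $\osc_Sf_S=0$.

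Moreover $f_S\leq f\leq f_S+\osc_Sf$, and so
\[
\osc_TP(f)\leq\osc_Sf+\osc_TP(f_S).
\]
Take $S'\in\Gamma\cap[S,2S]$. Iterating Proposition~\ref{prop:decay}, we find
\[
\osc_{\Lambda^jS'}P(f_S)\leq\kappa^j\omega\quad\text{for all }j\geq0.
\]
The theorem follows with $\gamma=-\log\kappa/\log\Lambda$.
\end{proof}

\section{Base loci}
We return to a normal projective variety $X$ over an algebraically closed field $k$.

\subsection{Base loci in terms of vanishing orders}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Fix very ample divisors $H_1,\dots,H_\rho$ whose classes form a basis of $N^1(X)_{\mathbb R}$. Changing $A$ only changes $C$. We may thus take $A=\sum_jH_j$ and embed $X$ by $|A|$.

Let $K=k((\varpi^{\mathbb R}))$ be the field of Hahn series, with $|\varpi|=e^{-1}$. It is complete and algebraically closed, and $X_K$ is normal. Let $\gamma$ be the exponent in Theorem~\ref{thm:C} for $X_K$. We shall prove the theorem with $\theta=\gamma/(1+\gamma)$.

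\textbf{Step 1}. We encode the linear series in an envelope.

Let $\epsilon\in(0,1)$. There is an effective $\mathbb Q$-Cartier divisor $E$ with $v(E)\leq\nu(D,v)+\epsilon$ such that $D+\epsilon A-E$ is ample. Choose a rational class $D'$ close to $D+\epsilon A$, so that $D'-E$ and $D+2\epsilon A-D'$ are ample. We can write
\[
D'=aA-B,\qquad B=\sum_jb_jH_j,\qquad b_j\in\mathbb Q\cap[1,2a),
\]
where the positive integer $a$ depends only on $\mathcal K$.

After moving the $H_j$ in their linear systems, we may assume that $\sum_jH_j$ is reduced and does not contain $V$. The $\mathbb Q$-divisor $aA-B-E$ is ample. Hence for some sufficiently divisible $m_0$ there is $s\in H^0(X,m_0aA)$ with
\[
\operatorname{div}s\geq m_0B,\qquad v(s)=m_0v(E).
\]

For a point $x$ of $X_K$, let $|h_j|(x)$ be the absolute value at $x$ of a local equation of $H_j$ near the reduction of $x$. Put
\[
f=\frac1a\max\Bigl\{\sum_jb_j\log|h_j|,\,-1\Bigr\}.
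\]
If $d(x,y)<1$, the values of such a local equation at $x$ and $y$ differ by at most $d(x,y)$. Since $b_j\geq1$, it follows that $\osc_1f=0$. Theorem~\ref{thm:C} with $S=2$ gives
\begin{equation}\label{eq:mod}
\osc_TP(f)\leq C_1T^{-\gamma}\quad\text{for all }T>0,
\end{equation}
where $C_1$ depends only on the embedding of $X$. Note also that $(m_0a)^{-1}\log|s|\leq f$, and hence
\begin{equation}\label{eq:cand}
\frac1{m_0a}\log|s|\leq P(f).
\end{equation}

\textbf{Step 2}. We compare the valuation with its center.

Fix $T>0$. Take an extension $K'$ of $K$ which also contains the valued field $(k(X),e^{-Tv})$, compatibly with the inclusions of $k$. The map $\mathcal O_{X,V}\to K'$ defines a point $y$ of $X_K$, and it extends continuously to $\widehat{\mathcal O}_{X,V}$.

By Cohen's theorem, $\widehat{\mathcal O}_{X,V}$ has a coefficient field containing $k$. The composition
\[
\mathcal O_{X,V}\to k(V)\to\widehat{\mathcal O}_{X,V}\to K'
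\]
defines a second point $x$. The affine coordinates of $x$ and $y$ differ by elements of $\mathfrak m_V\widehat{\mathcal O}_{X,V}$. Since $v$ is normalized, $d(x,y)\leq e^{-T}$. From \eqref{eq:mod} and \eqref{eq:cand} we get
\[
P(f)(x)\geq-\frac{Tv(E)}a-C_1T^{-\gamma}.
\]

Let $\delta$ be any rational number with
\begin{equation}\label{eq:delta}
\delta>Tv(E)+aC_1T^{-\gamma}.
\end{equation}
By the definition of $P(f)$, there are a sufficiently divisible $m$ and a section $F\in H^0(X_K,maA)$ with
\[
|F|\leq e^{maf},\qquad|F|(x)>e^{-m\delta}.
\]

\textbf{Step 3}. We descend to $k$.

Expand $F=\sum_rF_r\varpi^r$ with $F_r\in H^0(X,maA)$. The part with $r\geq m\delta$ has norm at most $e^{-m\delta}$ everywhere, and $x$ lies on $V$. So there is $r_0<m\delta$ with $F_{r_0}|_V\neq0$.

Let $H$ be a prime component of $H_j$. The Gauss extension of the valuation $b_j^{-1}\ord_H$ is a point of $X_K^{\an}$. At this point $f=-1/a$ and
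\[
|F|=\max_r\exp\bigl(-r-b_j^{-1}\ord_HF_r\bigr).
\]
Hence $r_0+b_j^{-1}\ord_HF_{r_0}\geq m$. Since $X$ is normal, we conclude that
\[
\operatorname{div}F_{r_0}\geq m(1-\delta)B.
\]
Thus $D'+\delta B$ is represented by an effective $\mathbb Q$-Cartier divisor whose support does not contain $V$. Both $2aA-B$ and $D+2\epsilon A-D'$ are ample, so
\[
V\not\subseteq\Bp\bigl(D+(2\epsilon+2a\delta)A\bigr).
\]

Finally, take $T=(\nu(D,v)+\epsilon)^{-1/(1+\gamma)}$. Then \eqref{eq:delta} holds as soon as $\delta>(1+aC_1)(\nu(D,v)+\epsilon)^{\theta}$. Letting $\epsilon\to0+$, we obtain the theorem with $C=2a(1+aC_1)$.
\end{proof}

\subsection{Base loci in terms of volumes}
The following lemma is an algebraic version of Xia's loss of mass inequality \cite[Section~6]{Xia26}. Since $X$ may be singular and $k$ is arbitrary, we include the proof. As in \cite{Xia26}, it uses Okounkov bodies.

\begin{lemma}\label{lma:loss}
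Assume that $A$ is very ample. Let $D$ and $E$ be as in Theorem~\ref{thm:B}, and let $x\notin\Bm(D)$ be a closed point. Then there is a normalized valuation $v$ with center $x$ such that
\[
\vol D-\vol(D-E)\geq\left(\frac{\nu(D-E,v)}{A^{n-1}\cdot D}\right)^n\vol D.
\]
\end{lemma}
\begin{proof}
Let $p\colon Y\to X$ be the normalized blow-up of $x$, and write $\mathfrak m_x\mathcal O_Y=\mathcal O_Y(-G)$. Let $F$ be a prime component of $G$ with multiplicity $b\geq1$, and put $v=b^{-1}\ord_F$.

The divisor $p^*A-G$ is nef, and it is ample on $F$. Hence every effective $D''\sim_{\mathbb Q}D$ satisfies
\[
\ord_FD''\leq(p^*A-G)^{n-1}\cdot p^*D=A^{n-1}\cdot D=:w.
\]

Choose a flag on $Y$ which begins with $F$ and is smooth at its last point. Let $\mathcal P$ be the Okounkov body of $D$. Let $\mathcal P'\subseteq\mathcal P$ be the Okounkov body of $D-E$, translated by the valuation vector of $E$. By \cite{LM09,KK12}, their Euclidean volumes are $\vol D/n!$ and $\vol(D-E)/n!$.

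The minimum of the first coordinate on the Okounkov body of a big divisor is its asymptotic vanishing order along $F$. Since $x\notin\Bm(D)$, the first coordinate has minimum $0$ on $\mathcal P$, and it is at most $w$ there. On $\mathcal P'$ it is at least $\lambda:=\nu(D-E,v)$. In particular, $\lambda\leq w$.

Shrink $\mathcal P$ by the factor $\lambda/w$ towards a point at which the first coordinate vanishes. The resulting body lies in $\mathcal P$ and meets $\mathcal P'$ in a set of measure zero. The inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We may assume that $A$ is very ample. Both $D-E$ and $E$ are pseudoeffective, and the pseudoeffective cone contains no line. So $D-E$ lies in a bounded set depending only on $\mathcal K$. For a closed point $x\notin\Bm(D)$, Lemma~\ref{lma:loss} gives a normalized valuation $v$ with center $x$ and
\[
\nu(D-E,v)\leq(A^{n-1}\cdot D)\left(1-\frac{\vol(D-E)}{\vol D}\right)^{1/n}.
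\]
It remains to apply Theorem~\ref{thm:A} to $D-E$ and $v$.
\end{proof}

\end{document}
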